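\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
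\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title[A canonical bundle formula modulo $p$]{On a canonical bundle formula modulo $p$ and the $F$-purity of log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the canonical bundle formula and adjunction after reduction modulo $p$. We show that a log canonical pair of any dimension is of dense $F$-pure type if the Calabi--Yau fibration over its minimal center has monodromy of multiplicity one. This condition holds, for example, whenever the fibers admit a maximal degeneration. No ordinarity conjecture is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Adjunction to a log canonical center $W$ of higher codimension goes through a fibration. One replaces $W$ with a log Calabi--Yau fibration $S \to W$, called its source, and applies the canonical bundle formula \cite{Kaw98,Kol13}. This equips $W$ with a boundary part and a moduli part. Filipazzi extended the construction to generalized pairs \cite{Fil20}, and applied it to the conjecture of Prokhorov and Shokurov on the moduli part \cite{PS09}. The qualitative half of that conjecture is now a theorem of Bakker, Filipazzi, Mauri and Tsimerman; see \cite{HLS26} for a second proof.

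\begin{theorem}[\cite{BFMT}]
The moduli b-divisor of an lc-trivial fibration whose boundary is effective on the generic fiber is b-semi-ample.
\end{theorem}

So, in characteristic $0$, one may replace the moduli part with a general divisor in its $\Q$-linear system, and create no new singularities. In characteristic $p$ there is no such choice. The Frobenius morphism singles out one boundary on $W$, Schwede's $F$-different \cite{Sch09,DS17}, in which the moduli part is represented by a Hasse invariant. This divisor changes with $p$, and its singularities decide whether the ambient pair is $F$-pure. Hence, they decide the following well-known conjecture, whose converse was proved by Hara and Watanabe \cite{HW02}.

\begin{conjecture}\label{conj}
A complex log canonical pair is of dense sharply $F$-pure type.
\end{conjecture}

The klt case is due to Hara \cite{Har98} and Mehta--Srinivas \cite{MS97}, and to Takagi \cite{Tak04} for pairs. Fujino and Takagi treated isolated singularities whose source has dimension at most two \cite{FT13}, and Hern\'andez treated polynomials with algebraically independent coefficients \cite{Her16}. In general, Takagi \cite{Tak13} deduced Conjecture \ref{conj} from the weak ordinarity conjecture of Musta\c{t}\u{a} and Srinivas \cite{MS11}, which is open already for Calabi--Yau threefolds over $\Q$.

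The aim of this note is to show that variation of the fibers of $S \to W$ can take the place of the ordinarity conjecture. We first say what kind of variation is needed.

Let $K$ be an algebraically closed field of characteristic $0$, and let $(F,B)$ be a projective klt pair of dimension $n$ over $K$ with $K_F+B \sim_\Q 0$. Let $r_0$ be the least positive integer with $r_0(K_F+B)\sim 0$. An $r_0$-th root $\omega$ of a trivializing section defines a cyclic cover of $F$. Let $\widetilde F$ be an equivariant smooth projective model of this cover. Then $\omega$ is a regular $n$-form on $\widetilde F$, and it spans the eigenspace of $H^0(\widetilde F,\omega_{\widetilde F})$ for a character $\chi$ of the covering group. The derivations of $K$ over $\Q$ act on the eigenspace
$$
H=H^n_{\dR}(\widetilde F/K)_\chi
$$
through the Gauss--Manin connection. Let $V\subset H$ be the span of $\omega$ and all its iterated derivatives.

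\begin{defn}\label{def}
We say that $(F,B)$ has \emph{multiplicity one} if, for some choice of $\widetilde F$, there is no non-zero horizontal linear map $V \to H/V$.
\end{defn}

This is a condition in characteristic $0$. It holds if $(F,B)$ has a maximal degeneration, if its Yukawa coupling is not zero, or if $V$ is stable under complex conjugation (Lemma \ref{criterion}). Our main result is the following.

\begin{theorem}\label{main}
Let $(X,\Delta)$ be a complex log canonical pair, where $\Delta$ is a $\Q$-divisor. Let $x\in X$ be a closed point, $W$ the minimal log canonical center through $x$, and $S \to W$ a source. Assume that a connected component of the geometric generic fiber of $S\to W$ has multiplicity one. Then $(X,\Delta)$ is of dense sharply $F$-pure type at $x$.

If all the data are defined over $\Qb$, then there is a number field $E$ such that, for all but finitely many primes $s$ of $E$ of degree one, $(X_s,\Delta_s)$ is sharply $F$-pure at $x_s$, and $W_s$ is its minimal center of $F$-purity through $x_s$.
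\end{theorem}

The primes of degree one have density one. There is no assumption on the dimension, or on the fiber of $S\to W$ over $x$. That fiber may be very singular, may have excess dimension, or may be a Calabi--Yau manifold for which no ordinary prime is known.

Theorem \ref{main} follows from a statement about fiber spaces. It is the counterpart modulo $p$ of the fact that the base of a klt log Calabi--Yau fibration is klt.

\begin{theorem}\label{fibration}
Let $(S,B)$ be a klt pair over $\Qb$ with $K_S+B\sim_\Q 0$, and let $f\colon S\to W$ be a contraction onto an affine variety. Assume that the geometric generic fiber has multiplicity one. Then there is a number field $E$ such that, for all but finitely many primes $s$ of $E$ of degree one, $(S_s,B_s)$ is globally $F$-split, and $W_s$ with its $F$-different is strongly $F$-regular.
\end{theorem}

Definition \ref{def} uses all derivations over $\Q$. Thus, it also applies to a single complex variety with transcendental moduli. This gives the following case of the global version of Conjecture \ref{conj} (cf.\ \cite{SS10}).

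\begin{theorem}\label{global}
Let $(X,\Delta)$ be a complex projective log canonical pair with $K_X+\Delta\sim_\Q 0$. Assume that a minimal stratum of a dlt model has multiplicity one. Then $(X,\Delta)$ is of dense globally $F$-split type.
\end{theorem}

These results fall short of Conjecture \ref{conj}. They leave out the fibers whose Hodge structure has a non-trivial constant tensor factor, and for those the problem is one about varieties over number fields (Remark \ref{sharp}). They also do not address the effective half of the conjecture of Prokhorov and Shokurov.

Let us describe the proof of Theorem \ref{fibration}. After taking covers, we have a smooth variety $Z$, projective over $\A^d$, and a top form $\Omega$. We must solve $C(h\Omega)=\Omega$, where $C$ is the Cartier operator and $h$ is a regular function. By Deligne--Illusie \cite{DI87}, $\Omega$ is the image under $C$ of a de Rham class. In \cite{Har98,MS97}, a vanishing theorem turns such a class into a form. That step needs an ample twist along the fibers, which we do not have. Instead, we use the decomposition theorem to move the class into the module over the Weyl algebra generated by the forms $h\Omega$. Then we integrate by parts. Multiplicity one guarantees that the projector onto this module commutes with Frobenius.

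Two other ingredients are not new. Bounding the zeros of a Hasse invariant by its Picard--Fuchs equation goes back to Igusa, and was carried out for Calabi--Yau families by Ogus \cite{Ogu01}. The comparison of endomorphisms through $L$-functions in Lemma \ref{adapted} is a standard device for compatible systems, see for instance \cite{DA20}.

In Section 2, we collect some facts about the Cartier operator. In Section 3, we study the multiplicity one condition. Section 4 treats fiber spaces, and Section 5 applies the result to log canonical centers.

\section{Some notions about Frobenius splittings}

We follow \cite{Kol13} for the terminology of pairs. A \emph{contraction} is a projective morphism $f\colon S\to W$ with $f_*\cO_S=\cO_W$. A property holds for \emph{almost all} primes if it holds for all but finitely many. Data over a number field $E$ are always spread out over a ring $\cO_E[1/m]$, and a subscript $s$ denotes reduction at a prime $s$. We only use unramified primes of degree one, so the residue field is $\F_p$.

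\subsection*{The Cartier operator}
Let $X$ be a normal variety over a perfect field of characteristic $p$. The Cartier operator $C$ acts on rational top forms. It is additive and satisfies $C(h^p\theta)=hC(\theta)$. In local coordinates $t_1,\ldots,t_d$, with $dt=dt_1\wedge\cdots\wedge dt_d$ and $0\le I_j\le p-1$, it is given by
\begin{equation}\label{cartier}
C(t^I\,dt)=\begin{cases} dt & \text{if } I=(p-1,\ldots,p-1),\\ 0&\text{otherwise.}\end{cases}
\end{equation}
It commutes with finite separable extensions of the function field, and with residues of logarithmic forms.

Let $r$ be an even integer dividing $p-1$, and let $\sigma$ be a non-zero rational $r$-canonical form. Write $\sigma=u\theta^{r}$, with $\theta$ a rational top form, and set
$$
\phi_\sigma(h)=C\bigl(h\,u^{-(p-1)/r}\theta\bigr)/\theta .
$$
This does not depend on $\theta$. The map $\phi_\sigma$ is \emph{$p^{-1}$-linear}: it is additive, and $\phi_\sigma(a^ph)=a\phi_\sigma(h)$. It has the following properties.
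\begin{enumerate}
\item[(P1)] It commutes with finite separable extensions of the function field. If $\sigma=\Omega^r$, then $C(h\Omega)=\phi_\sigma(h)\Omega$.
\item[(P2)] If $\sigma$ generates $\cO_X(r(K_X+\Delta))$ and $\Delta\geq 0$, then $\phi_\sigma$ maps $\cO_X((p-1)\Delta)$ to $\cO_X$. In particular, it preserves $\cO_X$.
\item[(P3)] In the situation of (P2), let $S$ be a stratum of $\Delta^{=1}$. Assume that $(X,\Delta)$ is simple normal crossing with reduced boundary at the generic point of $S$, and let $\sigma_S$ be the residue of $\sigma$. Then $\phi_\sigma(h)|_S=\phi_{\sigma_S}(h|_S)$ for every $h$ regular at that point.
\end{enumerate}
Here (P2) is checked in codimension one, and (P3) is the compatibility of $C$ with residues.

In the situation of (P2), the pair $(X,\Delta)$ is \emph{sharply $F$-pure} at $x$ if $\phi_\sigma(\cO_{X,x})=\cO_{X,x}$. It is \emph{globally $F$-split} if $\phi_\sigma(h)=1$ for a global regular function $h$. Its \emph{centers of $F$-purity} are the subvarieties whose ideal is preserved by $\phi_\sigma$.

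A non-zero $p^{-1}$-linear map $\phi$ of a normal ring $R$ of finite type corresponds to an effective divisor $\Delta_\phi$ on $\Spec R$. The pair $(\Spec R,\Delta_\phi)$ is \emph{strongly $F$-regular} if and only if $0$ and $R$ are the only ideals preserved by $\phi$. When $\phi$ is induced by $\phi_\sigma$ on a center or on the base of a fibration, $\Delta_\phi$ is called the \emph{$F$-different}. See \cite{Sch09,DS17} for these notions.

A complex pair is of \emph{dense sharply $F$-pure type} at $x$ if it has a model over a finitely generated ring $A\subset\C$ whose fibers over a Zariski dense set of closed points of $\Spec A$ are sharply $F$-pure at $x$. \emph{Dense globally $F$-split type} is defined in the same way.

\subsection*{Descent and specialization}
The next two lemmas let us pass to finite covers and to families.

\begin{lemma}\label{trace}
Let $R\subset R'$ be a finite extension of normal domains of finite type over $\F_p$, of degree $m$ prime to $p$. Let $\phi$ be a $p^{-1}$-linear map of $\Frac R'$ that preserves $\Frac R$. If $\phi(ch)=1$ for some $c\in R$ and $h\in R'$, then $\phi(ch')=1$ for some $h'\in R$.
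\end{lemma}

\begin{proof}
The field extension is separable, so we can write $h=\sum a_jb_j^p$ with $a_j\in\Frac R$ and $b_j\in \Frac R'$. Since $\Tr(b^p)=\Tr(b)^p$, we get
$$
\phi(c\Tr h)=\sum\phi(ca_j)\Tr b_j=\Tr\phi(ch)=m .
$$
As $R$ is normal, $h'=\Tr(h)/m$ lies in $R$.
\end{proof}

\begin{lemma}\label{specialize}
Let $X\to P$ be a flat morphism of varieties over $\F_p$, with normal and integral geometric fibers and a section $x$. Assume that $P$ is smooth and geometrically connected, with \'etale coordinates $z_1,\ldots,z_m$. Let $\sigma=(dz)^r\wedge\sigma_{X/P}$ generate $\cO_X(r(K_X+\Delta))$, with $\Delta\ge0$. Let $h$ be a regular function on $X$ such that $\phi_\sigma(h)=1$ along $x(P)$. Then, for a general point $a\in P(\overline{\F}_p)$, the function $\phi_{\sigma_a}(h|_{X_a})$ does not vanish at $x(a)$. Here $\sigma_a$ is the restriction of $\sigma_{X/P}$ to $X_a$.
\end{lemma}

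\begin{proof}
Put $a_j=z_j(a)$. The form $\sigma_a$ is the residue of $\sigma/\prod(z_j-a_j)^r$. By (P3),
$$
\phi_{\sigma_a}(h|_{X_a})=\phi_\sigma\Bigl(h\prod(z_j-a_j)^{p-1}\Bigr)\Big|_{X_a}.
$$
For $0\le I_j\le p-1$, set $I'_j=p-1-I_j$ and $\psi_I=x^*\phi_\sigma(z^Ih)\in\cO(P)$. We have $\prod(z_j-a_j)^{p-1}=\sum_I a^{I'}z^I$. Hence, the $p$-th power of the value in question is the value at $a$ of the function $\sum_I z^{I'}\psi_I^p$. This function is not zero, because $\psi_0=1$ and the monomials $z^{I'}$ are linearly independent over the $p$-th powers.
\end{proof}

\section{Calabi--Yau pairs of multiplicity one}

Let $(F,B)$, $\widetilde F$ and $V\subset H$ be as in Definition \ref{def}. These data descend to the algebraic closure $K_0$ of a finitely generated subfield of $K$, and $V=V_0\otimes_{K_0}K$. A horizontal map over $K_0$ extends to one over $K$. So, multiplicity one over $K$ implies multiplicity one over $K_0$. The converse also holds, since a horizontal map over $K$ is constant for the derivations over $K_0$, and hence is defined over $K_0$.

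Spreading out gives a smooth projective family over a smooth $\Qb$-variety $U$. The space $H$ comes from a polarizable complex variation of Hodge structure $\mathbb H$ of weight $n$ on $U(\C)$, with $\Fil^n$ of rank one.

\begin{lemma}\label{criterion}
The pair $(F,B)$ has multiplicity one in each of the following cases:
\begin{itemize}
\item[(i)] $V\not\subset \Fil^1H$;
\item[(ii)] it has a maximal degeneration, that is, some local monodromy of $\mathbb H$ has a Jordan block of size $n+1$.
\end{itemize}
Condition (i) holds if the Yukawa coupling of $\omega$ is not zero, or if the local system underlying $V$ is stable under complex conjugation.
\end{lemma}

\begin{proof}
Any given horizontal map $V\to H/V$ is defined over $U$, after replacing $U$ with an \'etale cover of an open subset. By \cite[Proposition 1.13]{Del87}, $\mathbb H$ is a direct sum of sub-variations that are irreducible as local systems. Moreover, the Hodge decomposition on an irreducible local system is unique up to a shift of the indices. Exactly one summand has a non-zero $(n,0)$-part, and this summand is $V$.

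In case (i), $V$ has non-zero parts of type $(n,0)$ and $(0,n)$. The Hodge types of $\mathbb H$ lie between these two. So, any summand isomorphic to $V$ as a local system has shift zero, and has a non-zero $(n,0)$-part. Thus, there is no second such summand.

In case (ii), some irreducible summand has a Jordan block of size $n+1$. By the monodromy theorem \cite[\S 6]{Sch73}, it has non-zero parts of type $(n,0)$ and $(0,n)$. So, it is $V$, and (i) holds.

Finally, the Yukawa coupling is the image in $H/\Fil^1H$ of the $n$-th derivatives of $\omega$, and the conjugate of $\omega$ has type $(0,n)$.
\end{proof}

The hypothesis will be used only through the projector $e$ in the following situation.

\begin{setup}\label{setup}
We work over a number field $E$. Let $T$ be a normal, geometrically integral, affine variety, with a finite surjective morphism $t=(t_1,\ldots,t_d)\colon T\to\A^d$. Let $Z$ be a smooth variety of dimension $N=n+d$, and let $g\colon Z\to T$ be a projective surjective morphism with geometrically connected generic fiber. Let $\Omega\in H^0(Z,\omega_Z)$ be non-zero.

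Fix $0\neq c\in E[t]$ such that $U=\{c\neq0\}\subset T$ is \'etale over $\A^d$ and $g$ is smooth over $U$. Put $\cH=H^n_{\dR}(Z_U/U)$, with its Gauss--Manin connection $\nabla$ and its Poincar\'e pairing $\langle\ ,\ \rangle$. Write $\Omega=dt\wedge\omega$ over $U$. We assume that $\omega$ vanishes nowhere as a section of $\cH$, and we let $\cV\subset\cH$ be the sub-connection it generates.

Finally, a finite cyclic group acts on $Z_U$ over $U$, and $\omega$ is an eigenvector with character $\chi$. We assume that there is no non-zero horizontal map $\cV\to\cH_\chi/\cV$.
\end{setup}

The connection $\cH$ is semisimple. Let $e_0$ be the projector onto those isotypic components of $\cH$ that meet $\cV$. It is a \emph{central} idempotent of $\End_\nabla(\cH)$. Let $e_\chi$ be the projector onto $\cH_\chi$. By the last assumption,
$$
e=e_0e_\chi
$$
is a horizontal projector onto $\cV$. We denote its transpose by $e^\vee$.

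For almost all $s$, we have $\cH_s=H^n_{\dR}(Z_{U,s}/U_s)$. The absolute Frobenius induces a $p$-linear map $\Fr\colon\cH_s\to\cH_s$. It factors through $H^n(Z_{U,s},\cO)$, and it sends the class of a \v{C}ech cocycle $(b_I)$ of functions to the class of $(b_I^p)$. In particular, its values are horizontal.

\begin{lemma}\label{adapted}
After enlarging $E$, we have $\Fr\circ e^\vee=e^\vee\circ\Fr$ on $\cH_s$ for almost all primes $s$ of degree one.
\end{lemma}

\begin{proof}
The transpose of $e_\chi$ reduces to an $\F_p$-linear combination of automorphisms, so it commutes with $\Fr$. It remains to treat the central idempotent $e_0^\vee$ of $\cE=\End_\nabla(\cH)$.

Take $\ell=3$. Let $\mathcal L=R^ng_*\Q_\ell$ on $U$, and let $\cE_\ell=H^0(U_{\Qb},\mathcal{E}nd\,\mathcal L)$. Since $\nabla$ is regular singular, the comparison theorems give $\dim\cE_\ell=\dim\cE$. Enlarge $E$ so that its absolute Galois group acts trivially modulo $\ell$ on a stable lattice of $\cE_\ell$. Then no element of this group has a root of unity other than $1$ as an eigenvalue. By generic base change, $\cE_\ell=H^0(U_{\bar s},\mathcal{E}nd\,\mathcal L)$ for almost all $s$.

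For almost all $s$, the connection $\cH$ defines an overconvergent $F$-isocrystal $\cH^\dagger$ on $U_s$, whose fibers are the crystalline cohomology groups of the fibers of $g$ \cite[Th\'eor\`eme 5]{Ber86}. Let $\cE_p$ be the algebra of its horizontal endomorphisms. There is an injection $\cE\otimes_E\Q_p\to\cE_p$.

By \cite{KM74}, $\mathcal{E}nd\,\mathcal L$ and $\mathcal{E}nd\,\cH^\dagger$ have the same $L$-function on $U_s$, and both are pure of weight $0$. We apply the trace formula and the upper bound on weights in both theories \cite{Del80,ELS93,Ked06b}. In each of them, the reciprocal poles of this $L$-function of absolute value $p^d$, counted with multiplicity, are the eigenvalues of Frobenius on $H^{2d}_c$. Both coefficient objects are self-dual. So, by Poincar\'e duality (see \cite{Ked06a} for the $p$-adic case), Frobenius has the same eigenvalues on $\cE_p$ and on $\cE_\ell$.

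In particular, these spaces have the same dimension, and $\cE_p=\cE\otimes_E\Q_p$. Frobenius acts on this semisimple algebra by a $\Q_p$-algebra automorphism. Its restriction to the center has finite order, so its eigenvalues there are roots of unity. By the choice of $E$, it acts trivially on the center.

Thus, $e_0^\vee$ commutes with the crystalline Frobenius at every closed point of $U_s$. For almost all $s$, it is defined integrally and the relative de Rham cohomology groups of the model are locally free. Reducing modulo $p$, we see that $e_0^\vee$ commutes with $\Fr$ at every closed point, and hence on $\cH_s$.
\end{proof}

\section{A canonical bundle formula modulo \texorpdfstring{$p$}{p}}

The following is the key step. Its hypotheses concern only the open set $U$, while the function it produces is regular on all of $T_s$.

\begin{proposition}\label{key}
In Setup \ref{setup}, enlarge $E$ as in Lemma \ref{adapted}. Then, for almost all primes $s$ of degree one, there is $h\in\cO(T_s)$ with $C(ch\Omega)=\Omega$.
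\end{proposition}

We first record how $C$ is related to $\Fr$. Represent $\alpha\in\cH_s$ by a \v{C}ech--de Rham cocycle, and let $\alpha_i$ be its components of \v{C}ech degree $0$. They are relative $n$-forms, and their differences are exact. So, the forms $C(dt\wedge\alpha_i)$ glue to a global form $dt\wedge\cC(\alpha)$. This defines a map
$$
\cC\colon\cH_s\longrightarrow H^0(Z_{U,s},\omega_{Z_{U,s}/U_s})\subset\cH_s .
$$
For all $\alpha,\beta\in\cH_s$, we have
\begin{equation}\label{duality}
\langle\cC\alpha,\beta\rangle\,dt=C\bigl(\langle\alpha,\Fr\beta\rangle\,dt\bigr).
\end{equation}
Indeed, let $(b_I)$ be the component of $\beta$ of \v{C}ech degree $n$. The left-hand side is the trace along $g$ of the cocycle $C(dt\wedge\alpha_{i_0})\,b_I=C(dt\wedge\alpha_{i_0}b_I^p)$. The trace of the cocycle $dt\wedge\alpha_{i_0}b_I^p$ is $\langle\alpha,\Fr\beta\rangle\,dt$. Now, $C$ is the Grothendieck trace of the Frobenius morphism. So, by transitivity of traces, it commutes with the trace along $g$.

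\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: the direct image as a module over the Weyl algebra.}
Consider the complex $\Omega_Z^\bullet[\partial_1,\ldots,\partial_d]$, with differential
$$
\alpha\,\partial^I\longmapsto d\alpha\,\partial^I-\sum_j dt_j\wedge\alpha\,\partial_j\partial^I .
$$
Let $K^\bullet$ be its total \v{C}ech complex for a finite affine cover of $Z$. The Weyl algebra $D=E\langle t,\partial\rangle$ acts on $K^\bullet$. The element $\partial_j$ acts by multiplication, and $t_j$ sends $\alpha\,\partial^I$ to $t_j\alpha\,\partial^I-I_j\,\alpha\,\partial^I/\partial_j$. The complex $K^\bullet[N]$ computes the direct image of the $\mathcal D$-module $\cO_Z$ under the projective morphism $Z\to\A^d$ \cite{HTT08}. Its terms are free over $E[\partial]$. Setting $\partial=0$ gives the \v{C}ech--de Rham complex of $Z$.

Put $M=H^N(K^\bullet)$, and let $\xi\in H^2_{\dR}(Z)$ be the class of an ample line bundle. By the decomposition theorem and the relative hard Lefschetz theorem \cite{BBD82}, together with the Riemann--Hilbert correspondence:
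\begin{itemize}
\item[(a)] $M$ is a semisimple $D$-module of finite length;
\item[(b)] $\xi^j\colon H^{N-j}(K^\bullet)\to H^{N+j}(K^\bullet)$ is an isomorphism for all $j\geq 0$.
\end{itemize}

On $Z_U$, the forms $dt_j$ are pointwise independent. By exactness of the Koszul complex, $\alpha\mapsto dt\wedge\alpha$ is a quasi-isomorphism from $\Omega^\bullet_{Z_U/U}[-d]$ to $\Omega^\bullet_{Z_U}[\partial]$. This holds over any base ring. So, restriction to $Z_U$ gives a $D$-linear map $\rho\colon M\to\cH$, which identifies $\cH$ with $M[1/c]$.

By (a), we have $M=M_0\oplus\ker\rho$. Every non-zero $D$-submodule of $\cH$ meets $\rho(M_0)$, so $\rho(M_0)$ is the socle of $\cH$. Hence, $e$ preserves it. We extend $e$ to $M$ by zero on $\ker\rho$. Then $\rho e=e\rho$.

Let $h_1,\ldots,h_m$ generate $\cO(T)$ as an $E[t]$-module. The top forms $ch_i\Omega$ are closed, and define classes $[ch_i\Omega]\in M$. We claim that
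\begin{equation}\label{generation}
eM\subset M':=\sum_i D\cdot[ch_i\Omega].
\end{equation}
Indeed, $M'[1/c]=\cV=(eM)[1/c]$, and $eM$ has no $c$-torsion. So, every simple submodule of $eM$ meets $M'$, and is contained in it.

\smallskip
\emph{Step 2: reduction modulo $p$.}
The complex $K^\bullet$ is defined over $A=\cO_E[1/m']$ for some $m'$. Its cohomology groups are finitely generated over the Weyl algebra $D_A$. To see this, filter by the degree in $\partial$ minus the degree of the form. The graded complex is a Koszul complex of coherent sheaves on $Z\times\A^d$, which is proper over $\Spec A[t,\partial]$.

By generic freeness, after enlarging $m'$, all $H^j(K_A^\bullet)$ are flat over $A$. So, they commute with reduction at every $s$. Enlarging $m'$ again, we may assume that $e$ and $\rho$ are defined over $A$, and that (b) and \eqref{generation} hold over $A$. Then (b) and \eqref{generation} hold at $s$. We also assume $p>N$.

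\smallskip
\emph{Step 3: surjectivity of the Cartier map on $M_s$.}
Consider the maps
\begin{equation}\label{edge}
M_s\xrightarrow{\ \partial=0\ }H^N_{\dR}(Z_s)\xrightarrow{\ \varepsilon\ }H^0(Z_s,\omega_{Z_s}),
\end{equation}
where $\varepsilon$ represents a class locally by top forms and applies $C$. Call the composite $\cC_M$. It kills $\sum_j\partial_jM_s$, and it sends the class of a global top form $\theta$ to $C(\theta)$. Over $U_s$, we have $\cC_M(\eta)=dt\wedge\cC(\rho\eta)$.

We claim that $\cC_M$ is surjective. The variety $Z_s$ is smooth of dimension less than $p$, and it lifts to $\Z/p^2$. By \cite{DI87}, the Frobenius pushforward of its de Rham complex is the direct sum of its shifted cohomology sheaves; no properness is needed. Therefore, $\varepsilon$ is surjective. As $\xi$ is Zariski locally zero, $\varepsilon$ kills $\xi\cup H^{N-2}_{\dR}(Z_s)$. So, it suffices to show
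\begin{equation}\label{lefschetz}
H^N_{\dR}(Z_s)=\operatorname{im}(M_s)+\xi\cup H^{N-2}_{\dR}(Z_s).
\end{equation}

We work in the derived category of $\F_p[\partial]$-modules. By (b) and Deligne's criterion \cite{Del68}, $K_s^\bullet$ is the direct sum of its shifted cohomology modules. Consider the morphism
$$
(\mathrm{incl},\xi)\colon\ \tau_{\le N}K_s^\bullet\oplus K_s^\bullet[-2]\longrightarrow K_s^\bullet .
$$
It is a split surjection on each cohomology module. This is clear in degrees at most $N$, and in degree $N+j>N$ a section is $\xi^{j-1}\circ(\xi^j)^{-1}$. Since source and target are sums of their cohomology modules, these sections define a morphism in the opposite direction. The composite is the identity on the cohomology of $K_s^\bullet$, so it is an automorphism of $K_s^\bullet$. Thus, $(\mathrm{incl},\xi)$ is a split epimorphism.

Now, apply $-\otimes^{\mathbf L}_{\F_p[\partial]}\F_p$ and take $H^N$. The first summand gives $M_s/\sum\partial_jM_s$, the second gives $H^{N-2}_{\dR}(Z_s)$, and the target gives $H^N_{\dR}(Z_s)$. This proves \eqref{lefschetz}.

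\smallskip
\emph{Step 4: conclusion.}
By Step 3, there is $\eta\in M_s$ with $\cC_M(\eta)=\Omega$. Put $\alpha=\rho\eta$, so that $\cC\alpha=\omega$. By \eqref{duality} and Lemma \ref{adapted}, for every $\beta\in\cH_s$ we have
$$
\langle\cC(e\alpha),\beta\rangle\,dt
=C\bigl(\langle\alpha,\Fr(e^\vee\beta)\rangle\,dt\bigr)
=\langle\omega,e^\vee\beta\rangle\,dt
=\langle\omega,\beta\rangle\,dt .
$$
Hence, $\cC(e\alpha)=\omega$. So, $\cC_M(e\eta)=\Omega$ over $U_s$, and therefore on $Z_s$.

By \eqref{generation}, $e\eta=\sum P_i[ch_i\Omega]$ for some $P_i\in D_s$. Write $P_i=q_i(t)+\sum_j\partial_jP_{ij}$, and set $h=\sum q_ih_i$. Then $e\eta\equiv[ch\Omega]$ modulo $\sum\partial_jM_s$. Thus, $C(ch\Omega)=\cC_M(e\eta)=\Omega$.
\end{proof}

The source of a log canonical center may have disconnected fibers. So, we prove Theorem \ref{fibration} in a slightly more general form.

\begin{theorem}\label{general}
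Let $(S,B)$ be a klt pair over $\Qb$, and let $\sigma$ generate $\cO_S(r(K_S+B))$, with $r$ even. Let $f\colon S\to W$ be a projective surjective morphism onto a normal affine variety. Assume that a connected component $(F,B_F)$ of the geometric generic fiber has multiplicity one.

Then there is a number field $E$ such that almost all primes $s$ of degree one satisfy $p\equiv 1 \pmod r$ and have the following property. If $\phi_\sigma$ preserves the subring $\cO(W_s)$, then the only ideals of $\cO(W_s)$ that it preserves are $0$ and $\cO(W_s)$, and $\phi_\sigma(h)=1$ for some $h\in\cO(W_s)$.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to Setup \ref{setup}.}
Choose a Noether normalization $t\colon W\to\A^d$. Let $\widetilde F$ and $\omega$ be as in Definition \ref{def}. The forms $\sigma/(dt)^r$ and $\omega^r$ both generate $\cO_F(r(K_F+B_F))$. So, after rescaling $\omega$, they are equal.

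Let $L$ be a finite extension of $\Qb(W)$ over which $F$, $\widetilde F$, the group action and $\omega$ are defined. Let $T$ be the normalization of $W$ in $L$. Let $Z$ be a smooth variety, projective over $T$, with generic fiber $\widetilde F$. There is a dominant generically finite map $Z\dashrightarrow S$ over $W$. The pullback of $\sigma$ is $\Omega^r$, where $\Omega=dt\wedge\omega$.

The form $\Omega$ is regular on $Z$. Indeed, let $Q'\subset Z$ be a prime divisor. Its valuation restricts to $m\cdot\ord_Q$ for a divisorial valuation $\ord_Q$ of $\Qb(S)$ and some $m\geq1$. As $S$ is proper over $W$, $Q$ has a center on $S$. By the ramification formula, $\ord_{Q'}\Omega+1$ is $m$ times the log discrepancy of $Q$ with respect to $(S,B)$. This number is positive, so $\ord_{Q'}\Omega\geq0$.

Thus, for a suitable $c\in\Qb[t]$ and a number field $E$, we are in Setup \ref{setup}. We may assume that $U\to W_c=\{c\ne0\}$ is finite \'etale. We may also assume that $E$ contains the $r$-th roots of unity, so that $p\equiv1\pmod r$, and that Lemma \ref{adapted} applies.

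Fix a prime $s$ of degree one outside a sufficiently large finite set, and assume that $\phi=\phi_\sigma$ preserves $R=\cO(W_s)$. By (P1), $\phi$ extends to the function field of $Z_s$, and $C(h\Omega)=\phi(h)\Omega$. The function field of $T_s$ is generated over $\Frac R$ by $p$-th powers, so $\phi$ preserves it. By Proposition \ref{key} and Lemma \ref{trace}, there is $h_0\in R$ with
\begin{equation}\label{split}
\phi(ch_0)=1 .
\end{equation}

\smallskip
\emph{Step 2: the Hasse invariant.}
Choose $\beta\in\cH_s$ with $\langle\omega,\beta\rangle=1$. Replacing $\beta$ with $e^\vee\beta$, we may assume $\beta=e^\vee\beta$. Put $\mathfrak h=\langle\omega,\Fr\beta\rangle\in\cO(U_s)$. By \eqref{duality},
\begin{equation}\label{hasse}
\phi(h)\,dt=C(h\,\mathfrak h\,dt)\qquad\text{for all }h\in\cO(U_s).
\end{equation}

In characteristic $0$, the derivatives $\nabla^I\omega$ with $|I|\le k$ span $\cV$ for some $k$. The same $k$ works for almost all $s$. We claim that $\mathfrak h$ vanishes to order at most $k$ at every closed point $u\in U_s$.

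As $\langle\omega,\beta\rangle=1$, the image of $\beta$ in $H^n(Z_u,\cO)$ is not zero. Frobenius maps this group injectively to $H^n_{\dR}(Z_u)$, since the conjugate spectral sequence degenerates \cite{DI87}. So, $\Fr\beta$ does not vanish at $u$. By Lemma \ref{adapted}, it lies in $e^\vee\cH_s$, which is dual to $\cV_s$. Hence, $\langle\nabla^I\omega,\Fr\beta\rangle$ is not zero at $u$ for some $|I|\le k$. Since $\Fr\beta$ is horizontal, this function is $\partial^I\mathfrak h$. The claim follows.

\smallskip
\emph{Step 3: the ideals preserved by $\phi$.}
Assume $p>k+1$, and let $J\subset R$ be a non-zero ideal with $\phi(J)\subset J$. Since $U_s\to W_{c,s}$ is \'etale, $\cO(U_s)$ is generated over $R$ by $p$-th powers. So, $J'=J\cO(U_s)$ is preserved by $\phi$.

Let $u$ be a geometric closed point of $U_s$, and center the coordinates $t$ at $u$. Let $\mu$ be the order of $J'$ at $u$, and pick $h\in J'$ of order $\mu$. The expansion of $h\mathfrak h$ contains a monomial $t^I$ with $|I|\le\mu+k$. Choose $I'$ with $0\le I'_j\le p-1$ and $I_j+I'_j\equiv-1\pmod p$. By \eqref{cartier} and \eqref{hasse}, $\phi(t^{I'}h)$ has order at most $|I|/p$ at $u$. Therefore, $p\mu\le\mu+k$, and $\mu=0$.

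Thus, $J'$ is the unit ideal, and $c^m\in J$ for some $m\geq0$. Take $m$ minimal, and suppose $m\geq1$. Put $j=\lceil(m-1)/p\rceil$. Then $j<m\le pj+1$, and \eqref{split} gives $c^j=\phi(c^{pj+1}h_0)\in J$. This is a contradiction, so $J=R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibration}]
Choose $\sigma$ as in Theorem \ref{general}. For almost all $s$, we have $\cO(W_s)=H^0(S_s,\cO_{S_s})$. By (P2), $\phi_\sigma$ preserves this ring. Now, Theorem \ref{general} gives both assertions.
\end{proof}

\section{Applications to log canonical pairs}

We recall the source of a center \cite[\S\S 4.2, 4.5 and 7.1]{Kol13}. Let $(X,\Delta)$ be log canonical, and let $W$ be the minimal log canonical center through $x$. If the pair is klt at $x$, we set $W=X$. Shrink $X$ so that it is affine, $W$ contains no smaller center, and $\cO_X(r(K_X+\Delta))$ has a generator $\sigma$ for some even $r$. Then $W$ is normal.

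Let $(Y,\Delta_Y)\to X$ be a dlt model. A \emph{source} of $W$ is a stratum $S$ of $(Y,\Delta_Y)$ that is minimal among those mapping onto $W$; here $Y$ itself counts as a stratum. Any smaller stratum would map onto a smaller center, so $S$ contains none. Hence, adjunction gives a klt pair $(S,\Delta_S)$, and the residue $\sigma_S$ of $\sigma$ generates $\cO_S(r(K_S+\Delta_S))$.

\begin{proof}[Proof of Theorem \ref{main}]
First, assume that the data are defined over $\Qb$. Apply Theorem \ref{general} to $(S,\Delta_S)\to W$, and let $s$ be one of the resulting primes, outside a finite set.

By (P2), $\phi_\sigma$ preserves $\cO(X_s)$. By (P3) applied on $Y_s$,
$$
\phi_\sigma(h)|_{S_s}=\phi_{\sigma_S}(h|_{S_s})\qquad\text{for all }h\in\cO(X_s).
$$
The restriction map $\cO(X_s)\to\cO(S_s)$ has image $\cO(W_s)$, and its kernel is the ideal of $W_s$. So, $\phi_\sigma$ preserves this ideal, $\phi_{\sigma_S}$ preserves $\cO(W_s)$, and the two induce the same map on $\cO(W_s)$.

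By Theorem \ref{general}, there is $h\in\cO(X_s)$ such that
\begin{equation}\label{unit}
\phi_\sigma(h)=1\quad\text{along }W_s .
\end{equation}
So, $(X_s,\Delta_s)$ is sharply $F$-pure along $W_s$. By the same theorem, $W_s$ contains no smaller center of $F$-purity. This proves the second assertion.

Now, consider a complex pair. Spread all the data out over a smooth affine $\Qb$-variety $P$ with $\Qb(P)\subset\C$. After shrinking $P$, it has \'etale coordinates $z$, and we get a flat affine family $\mathcal X\to P$ with normal integral geometric fibers. We also get a dlt model, a klt stratum $\mathcal S$ with normal image $\mathcal W\subset\mathcal X$, and a section $x\colon P\to\mathcal W$. We equip $\mathcal X$ with the form $(dz)^r\wedge\sigma$.

By the discussion at the beginning of Section 3, a component of the geometric generic fiber of $\mathcal S\to\mathcal W$ has multiplicity one, provided that $\Qb(P)$ is large enough. So, by the first part of the proof, \eqref{unit} holds on $\mathcal X_s$ for infinitely many $s$.

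By Lemma \ref{specialize}, for each such $s$, the fibers over the closed points of a dense open subset of $P_s$ are sharply $F$-pure at $x$. As $s$ varies, these points are Zariski dense in the model of $P$ over $\cO_E[1/m]$. The coordinate ring of that model is a finitely generated subring of $\C$ over which $(X,\Delta)$ is defined. This proves the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Spread out $(X,\Delta)$, a closed point, a generator $\sigma$ of $\cO_X(r(K_X+\Delta))$, the dlt model and its minimal stratum over $P$, as above. Now $\mathcal X\to P$ is a contraction, and the stratum $\mathcal S\to P$ satisfies the hypotheses of Theorem \ref{general}.

By (P2) and (P3), the maps attached to $\mathcal X_s$ and to $\mathcal S_s$ both preserve $\cO(P_s)$, and they agree on it. So, for infinitely many $s$, there is $h\in\cO(P_s)$ that is sent to $1$. By Lemma \ref{specialize}, for general $a\in P_s$, the map $\phi_{\sigma_a}$ is not zero on the constants. So, $(X_a,\Delta_a)$ is globally $F$-split. These points are Zariski dense, as before.
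\end{proof}

\begin{example}\label{example}
Let $n\geq1$, and let $G_0,G_1\in\Qb[x_0,\ldots,x_{n+1}]$ span a Lefschetz pencil of hypersurfaces of degree $n+2$. Set
$$
X=\{G_0+tG_1=0\}\subset\A^{n+2}\times\A^1 .
$$
Blowing up the $t$-axis $W$ resolves $X$. The exceptional divisor $S$ is the total space of the pencil over $W$, and it has discrepancy $-1$. Here $V$ is the vanishing cohomology, which is irreducible and real. By Lemma \ref{criterion} and the proof of Theorem \ref{main}, $X_s$ is $F$-pure for a set of primes of density one in some number field. The same holds along $W$ for every log canonical pair over $\Qb$ with a minimal center $W$ whose source has this geometric generic fiber, whatever its special fibers are.
\end{example}

\begin{remark}\label{sharp}
Let $F_0$ be a Calabi--Yau manifold over a number field. A cone over $F_0$ is $F$-pure at $s$ exactly when $F_{0,s}$ is globally $F$-split. So, the hypothesis of Theorem \ref{main} cannot be dropped without proving that every such $F_0$ has infinitely many $F$-split reductions. It is also not enough to ask that the moduli part is non-zero, since the same issue arises for a family of cones over $F_0\times C_t$, with $C_t$ a varying elliptic curve. In that case, $V=H^{0}(F_0,\omega_{F_0})\otimes H^1(C_t)$ occurs in $H$ more than once.
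\end{remark}

\begin{thebibliography}{BFMT25}

\bibitem[BBD82]{BBD82} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Ber86]{Ber86} P.~Berthelot, \emph{G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. Soc. Math. France 23 (1986).

\bibitem[BFMT25]{BFMT} B.~Bakker, S.~Filipazzi, M.~Mauri, J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, arXiv:2508.19215.

\bibitem[DA20]{DA20} M.~D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).

\bibitem[DS17]{DS17} O.~Das, K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 17 (2017).

\bibitem[Del68]{Del68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

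\bibitem[Del80]{Del80} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Del87]{Del87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67 (1987).

\bibitem[DI87]{DI87} P.~Deligne, L.~Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

\bibitem[ELS93]{ELS93} J.-Y.~\'Etesse, B.~Le Stum, \emph{Fonctions $L$ associ\'ees aux $F$-isocristaux surconvergents I}, Math. Ann. 296 (1993).

\bibitem[Fil20]{Fil20} S.~Filipazzi, \emph{On a generalized canonical bundle formula and generalized adjunction}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).

\bibitem[FT13]{FT13} O.~Fujino, S.~Takagi, \emph{On the $F$-purity of isolated log canonical singularities}, Compos. Math. 149 (2013).

\bibitem[Har98]{Har98} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).

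\bibitem[HW02]{HW02} N.~Hara, K.-i.~Watanabe, \emph{$F$-regular and $F$-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. 11 (2002).

\bibitem[Her16]{Her16} D.~Hern\'andez, \emph{$F$-purity versus log canonicity for polynomials}, Nagoya Math. J. 224 (2016).

\bibitem[HTT08]{HTT08} R.~Hotta, K.~Takeuchi, T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math. 236 (2008).

\bibitem[HLS26]{HLS26} Z.~Hu, K.~Liu, Y.~Shen, \emph{Semiampleness of Hodge line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.

\bibitem[KM74]{KM74} N.~Katz, W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Kaw98]{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors II}, Amer. J. Math. 120 (1998).

\bibitem[Ked06a]{Ked06a} K.~Kedlaya, \emph{Finiteness of rigid cohomology with coefficients}, Duke Math. J. 134 (2006).

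\bibitem[Ked06b]{Ked06b} K.~Kedlaya, \emph{Fourier transforms and $p$-adic ``Weil II''}, Compos. Math. 142 (2006).

\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200 (2013).

\bibitem[MS97]{MS97} V.~B.~Mehta, V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. 1 (1997).

\bibitem[MS11]{MS11} M.~Musta\c{t}\u{a}, V.~Srinivas, \emph{Ordinary varieties and the comparison between multiplier ideals and test ideals}, Nagoya Math. J. 204 (2011).

\bibitem[Ogu01]{Ogu01} A.~Ogus, \emph{On the Hasse locus of a Calabi--Yau family}, Math. Res. Lett. 8 (2001).

\bibitem[PS09]{PS09} Yu.~G.~Prokhorov, V.~V.~Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. 18 (2009).

\bibitem[Sch73]{Sch73} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

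\bibitem[Sch09]{Sch09} K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).

\bibitem[SS10]{SS10} K.~Schwede, K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).

\bibitem[Tak04]{Tak04} S.~Takagi, \emph{An interpretation of multiplier ideals via tight closure}, J. Algebraic Geom. 13 (2004).

\bibitem[Tak13]{Tak13} S.~Takagi, \emph{Adjoint ideals and a correspondence between log canonicity and $F$-purity}, Algebra Number Theory 7 (2013).

\end{thebibliography}

\end{document}
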